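\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}

\begin{document}

\title[Smooth solutions in big classes]{Smooth solutions to the complex
Monge-Amp\`ere equation in big classes on Hermitian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions with minimal singularities of the complex
Monge-Amp\`ere equation in a big class are smooth on the ample locus. The
manifold need not be K\"ahler and the class need not be closed or nef. If the
density is in $L^p$, $p>1$, and is smooth and positive only off an analytic
set, then the conclusion holds off that set.
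\end{abstract}

\maketitle

\section*{Introduction}

Let $(X,\omega)$ be a connected compact Hermitian manifold, $\dim X=n$, and let
$\theta$ be a smooth real $(1,1)$-form on $X$, closed or not. Write
$dd^c=i\p\bar\p$ and $\theta_u=\theta+dd^cu$. We assume that $\theta$ is
\emph{big}: there is a quasi-plurisubharmonic function $\rho$, smooth on a
Zariski open set $\Omega$ and equal to $-\infty$ off $\Omega$, such that
$\theta_\rho\ge a\omega$ for some $a>0$. The union of all such sets $\Omega$ is
the \emph{ample locus}. We are concerned with the regularity of solutions to
\begin{equation}\label{ma}
 (\theta+dd^c\vp)^n=e^{\lambda\vp}f\,\omega^n\quad\text{in }\Omega,
 \qquad \theta+dd^c\vp\ge0\quad\text{on }X,
\end{equation}
which have \emph{minimal singularities}, that is, $\vp-\phi$ is bounded below
for every $\theta$-psh function $\phi$ on $X$.

For $\lambda\geq0$ and $f\in L^p$, $p>1$, such solutions exist, after
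multiplying $f$ by a constant if $\lambda=0$. This is due to Boucksom,
Eyssidieux, Guedj and Zeriahi \cite{BEGZ} in the K\"ahler case, and to
Boucksom, Guedj and Lu \cite{BGL} in general. Whether they are smooth on the
ample locus when $f$ is smooth and positive was left open in \cite{BEGZ}. The
problem is listed in \cite{DGZ} and posed for non-closed forms in \cite{BGL}.
We answer it affirmatively.

\begin{theorem}\label{main}
Let $Z\subset X$ be a closed set of the form $\{\chi=-\infty\}$ with $\chi$
quasi-psh, for instance the empty set or a proper analytic subset. Let $f$ be
smooth and positive on $X\setminus Z$. Suppose that $\lambda\ge0$, or that
$\theta$ is closed and $\lambda\in\mathbb R$. If $\vp$ is a solution of
\eqref{ma} with minimal singularities and $e^{\lambda\vp}f\in L^p(X,\omega^n)$
for some $p>1$, then $\vp$ is smooth and $\theta_\vp$ is a Hermitian metric on
$\Omega\setminus Z$.
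\end{theorem}

Our starting point is the modified comparison principle of Ko\l odziej and
Nguyen \cite{KN15}. Their idea is to compare a function $u$ with a strictly
$\theta$-psh function $\psi$ only on the thin sets $\{u<\psi-M+s\}$, where
$M=\sup(\psi-u)$ and $s$ is small. There the errors caused by $d\theta$ become
negligible. We show that on the same sets the roughness of the solution
elsewhere becomes negligible as well. Below $\beta=dd^c|z|^2$.

\begin{theorem}[regularity near the infimum]\label{tool}
For $0<\gamma<1$ there is $\eta=\eta(n,\gamma)\in(0,1)$ with the following
property. Let $B\subset\C^n$ be a ball and $\lambda\ge0$. In a neighbourhood of
$\bar B$ let $\theta$ and $F$ be smooth, let $u\in C^\gamma$ be a $\theta$-psh
solution of
\[
 \theta_u^n=e^{F+\lambda u}\beta^n,
\]
and let $\psi$ be continuous and strictly $\theta$-psh. If $\psi<u$ on $\p B$
and $M=\sup_B(\psi-u)>0$, then $u$ is smooth on
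$\{z\in B: u<\psi-M+\eta M\}$.
\end{theorem}

For the proof we construct smooth functions within $O(\delta^\gamma)$ of $u$
whose Laplacians are at most $\delta^{-N}$. Yau's second order estimate,
used with an exponent of size $\log(1/\delta)$, improves this to
$\delta^{-Ns/M}$ on $\{u<\psi-M+s\}$. For small $s/M$ so slow a growth is
beaten by the rate of convergence. Since $\eta$ does not depend on $\psi$,
regularity then spreads to the whole set $\{u\le\psi\}$.

For a K\"ahler form $\theta$ and smooth positive $f$, smoothness is Yau's
theorem \cite{Yau}. The Hermitian version is due to Cherrier \cite{Ch} and
Tosatti-Weinkove \cite{TW}. Tsuji's barrier method \cite{Ts} extends it to nef
and big classes \cite{EGZ,BEGZ} and to semipositive big forms on Hermitian
manifolds \cite{GL}. Recently Badiane, Lu and Zeriahi \cite{BLZ} treated bounded
solutions of equations that are not monotone in the unknown. These proofs
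approximate the class by positive ones, which is impossible unless it is nef.
The canonical class of a projective manifold of general type is handled in
\cite{BEGZ} by passing to a birational model. For a general big class the best
results we know of are H\"older continuity on the ample locus \cite{DDGHKZ}
(see \cite{Da} for non-closed forms) and the Laplacian bound of Di Nezza and
Trapani for envelopes \cite{DT}. For singular densities, the smoothness results
of \cite{Pa,BBEGZ,DL,GL} require $\log f$ to be a difference of quasi-psh
functions. Theorem~\ref{main} puts no condition on the derivatives of $f$ near
$Z$, and in this respect it appears to be new even when $\theta$ is K\"ahler.

In the K\"ahler setting we obtain the following statement. Its last part covers
the K\"ahler-Einstein currents studied by Darvas and Zhang \cite{DZ} when $-K_X$
is big.

\begin{corollary}\label{kahler}
Let $\{\theta\}$ be a big cohomology class on a compact K\"ahler manifold and
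let $\mu$ be a smooth positive volume form of mass $\mathrm{vol}\{\theta\}$. The
positive current $T\in\{\theta\}$ with non-pluripolar product
$\langle T^n\rangle=\mu$ is a K\"ahler metric on the ample locus. So is
$\theta_\vp$ for any solution with minimal singularities of
$\langle\theta_\vp^n\rangle=e^{\lambda\vp}\mu$, $\lambda\in\mathbb R$.
\end{corollary}

Uniqueness for $\lambda=0$ is a second question raised in \cite{BGL}. It is
proved in \cite{KN19} for a Hermitian metric $\theta$ when $f$ is bounded away
from zero. Regularity gives it for our densities.

\begin{corollary}\label{unique}
Let $\lambda=0$ and let $f\in L^p$, $p>1$, be as in Theorem~\ref{main}. Then two
solutions of \eqref{ma} with minimal singularities differ by a constant.
\end{corollary}

We do not treat densities that are merely integrable, nor $\lambda<0$ for
non-closed forms.

Section~\ref{basic} contains the consequences of \cite{KN15} that we need, and
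Section~\ref{apriori} two a priori estimates. Theorem~\ref{tool} is proved in
Section~\ref{inf} and extended to compact sublevel sets in Section~\ref{sub}.
The global results are deduced in Section~\ref{global}.

\section{Comparison of $\theta$-psh functions in the Hermitian setting}
\label{basic}

In a coordinate ball $\theta+C\beta$ is a Hermitian metric for large $C$, and
$u$ is $\theta$-psh if and only if $u-C|z|^2$ is $(\theta+C\beta)$-psh. So the
local theory of \cite{KN15}, built on \cite{BT}, applies to every smooth real
$(1,1)$-form. In particular, for locally bounded $\theta$-psh functions the
measure $\theta_u^n$ is defined and is continuous under uniform convergence. As
mixed products are positive, $\theta_u\ge\theta'_{u'}\ge0$ implies
$\theta_u^n\ge(\theta'_{u'})^n$. We call $\psi$ \emph{strictly} $\theta$-psh if
locally $\theta_\psi\ge a\omega$ with $a>0$.

\begin{theorem}[\cite{KN15}, Theorem 3.1 and Corollary 3.4]\label{KN}
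Let $\theta$ be smooth near a closed ball $\bar B\subset\C^n$. Let $u,\psi$ be
bounded $\theta$-psh functions in $B$ with $\liminf_{z\to\p B}(u-\psi)\ge0$.

\emph{(a)} If $\theta_\psi\ge a\beta$, $a>0$, and $M=\sup_B(\psi-u)>0$, then
there is $C$ such that for all small $s>0$
\[
 \int_{\{u<\psi-M+s\}}\theta_\psi^n\le(1+Cs)\int_{\{u<\psi-M+s\}}\theta_u^n .
\]

\emph{(b)} If $\theta_u^n\le\theta_\psi^n$, then $\psi\le u$ in $B$.
\end{theorem}

\begin{lemma}\label{minimum}
Let $u,\psi$ be locally bounded $\theta$-psh functions in an open set
$U\subset X$, with $\theta_\psi\ge a\omega$, $a>0$. Suppose that
$m=\inf_U(u-\psi)$ is finite and that $E=\{u<\psi+m+s_0\}\Subset U$ for some
$s_0>0$. Then the inequality $2\theta_u^n\le\theta_\psi^n$ cannot hold on $E$.
\end{lemma}

\begin{proof}
Suppose it does. Take a coordinate ball $B=\{|z|<1\}\Subset U$ centred at a
limit point of a minimizing sequence for $u-\psi$. For small $\kappa>0$ the
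function $\psi'=\psi-\kappa|z|^2$ satisfies
$\theta_{\psi'}\ge(2/3)^{1/n}\theta_\psi$. Hence
$\theta_u^n\le\frac34\theta_{\psi'}^n$ on $E\cap B$. Moreover
$u-\psi'\ge m+\kappa|z|^2$ and $\inf_B(u-\psi')=m$. For small $s$ the set
$E_s=\{z\in B:u<\psi'+m+s\}$ lies in $E$ and is relatively compact in $B$. It
has positive volume, because an inequality between quasi-psh functions that
holds almost everywhere holds everywhere. Theorem~\ref{KN}(a) for $u$ and
$\psi'+m+\kappa$ gives
\[
 0<\int_{E_s}\theta_{\psi'}^n\le\tfrac34(1+Cs)\int_{E_s}\theta_{\psi'}^n ,
\]
which is false for small $s$.
\end{proof}

\begin{lemma}\label{touch}
Near a point $x$ let $u$ be continuous and $\theta$-psh, with
$\theta_u^n\ge e^G\omega^n$ for a continuous function $G$. If $v$ is smooth,
$\theta_v(x)>0$, and $v-u$ has a local minimum at $x$, then
$\theta_v^n\ge e^G\omega^n$ at $x$.
\end{lemma}

\begin{proof}
Use coordinates centred at $x$ and assume $v(x)=u(x)$. If the claim fails, then
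for small $\kappa,r>0$ the function $v'=v+\kappa(|z|^2-r^2)$ is $\theta$-psh
with $\theta_{v'}^n\le\theta_u^n$ in $\{|z|<r\}$, and $v'\ge u$ on the boundary.
Theorem~\ref{KN}(b) gives $v'(x)\ge u(x)$, a contradiction.
\end{proof}

The last fact is contained in \cite[Section 5]{KN15}; see also \cite{GL}.

\begin{lemma}\label{aux}
For $r>1$ there is $C_r$ such that for every $g\ge0$ with
$\|g\|_{L^r(X)}\le1$ there is a continuous $\omega$-psh function $w$ with
$-C_r\le w\le0$ and $\omega_w^n\ge C_r^{-1}g\,\omega^n$.
\end{lemma}

\begin{proof}
Solve $\omega_w^n=c(g+1)\omega^n$, $\sup w=0$, by \cite[Theorem 5.8]{KN15}. The
proof of \cite[Lemma 5.9]{KN15} bounds $c$ and $1/c$ in terms of an upper bound
for $\|g+1\|_{L^r}$ and a lower bound for $\int(g+1)^{1/n}\omega^n$. Then
\cite[Corollary 5.6]{KN15} bounds $w$.
\end{proof}

\section{A priori estimates of second and third order}\label{apriori}

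In this section we work on a ball in $\C^n$ or on a flat torus. Let $v$ be
smooth with $\theta_v>0$, and let $g=(g_{i\bar j})$ be the matrix of $\theta_v$.
Put
\[
 G=\log\det g,\quad \tau=\sum_k g_{k\bar k},\quad \sigma=\sum_k g^{k\bar k},
 \quad L=g^{i\bar j}\p_i\p_{\bar j},\quad \Delta=\sum_k\p_k\p_{\bar k}.
\]
Both estimates use that
\begin{equation}\label{sym}
 \p_kg_{i\bar j}-\p_ig_{k\bar j}\quad\text{and}\quad
 \p_k\p_{\bar l}g_{i\bar j}-\p_i\p_{\bar j}g_{k\bar l}
 \quad\text{do not depend on }v .
\end{equation}
Apply $\Delta$ to $G=\log\det g$ and use \eqref{sym}. At a point where $g$ is
diagonal, with eigenvalues $\nu_i$, we get
\begin{equation}\label{Ltau}
 L\tau\ge\Delta G+\sum_{i,j,k}\frac{|\p_kg_{i\bar j}|^2}{\nu_i\nu_j}-C\sigma ,
\end{equation}
where $C$ depends only on $\theta$.

The first lemma is a form of the estimate in \cite{Yau,Ch,TW}. What matters is
that the bound does not depend on $A$.

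\begin{lemma}\label{second}
Let $\theta$ be a Hermitian metric on a flat torus. There are $A_0$ and $C$,
depending only on $\theta$, such that for $A\ge A_0$, at a maximum point of
$\log(1+\tau)-Av$,
\[
 1+\tau\le\max\{-\Delta G,\ 1+Ce^G\}.
\]
\end{lemma}

\begin{proof}
By \eqref{sym}, $\p_i\tau=\sum_k\p_kg_{i\bar k}+t_i$ with $|t_i|\le C$. The
Cauchy-Schwarz inequality gives
\[
 |\p_i\tau|^2\le(1+\tau)\Big(\sum_k\frac{|\p_kg_{i\bar k}|^2}{\nu_k}
 +|t_i|^2\Big).
\]
Dividing by $\nu_i$, summing over $i$ and using \eqref{Ltau}, we obtain
\[
 L\log(1+\tau)\ge\frac{\Delta G-C\sigma}{1+\tau}.
\]
If $\theta\ge a\beta$, then $Lv\le n-a\sigma$. Suppose that $1+\tau>-\Delta G$
at the maximum point. There $0\ge-1-C\sigma+Aa\sigma-An$. For
$A\ge\max(1,2C/a)$ this yields $\sigma\le2(n+1)/a$. Finally
$\tau\le n\sigma^{n-1}e^G$.
\end{proof}

The second lemma is Calabi's estimate, in the local Hermitian form of Sherman
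and Weinkove \cite{SW}. We go through the proof because we need polynomial
dependence on the ellipticity.

\begin{lemma}\label{third}
Suppose that $G=F+\mu v$ with $\mu$ constant, and that
$\Lambda^{-1}\beta\le\theta_v\le\Lambda\beta$ on a ball $B$. Then on each
smaller concentric ball $|\p g|\le C\Lambda^k$. Here $k\geq1$ depends only on
$n$, and $C$ depends only on the balls and on bounds for $|\mu|$,
$\|\theta\|_{C^3}$ and $\|F\|_{C^3}$.
\end{lemma}

\begin{proof}
We write $K,K',K''\ge1$ for constants of the form $C\Lambda^k$. Let
$\nabla=\nabla'+\nabla''$ be the Chern connection of $g$, and take all norms
with respect to $g$. Regard $\Gamma_{ij}^k=g^{k\bar l}\p_ig_{j\bar l}$ as a
tensor, and set
\[
 S=|\Gamma|^2,\qquad Q=|\nabla'\Gamma|^2+|\nabla''\Gamma|^2 .
\]
The curvature is $R_{p\bar qj}{}^k=-\nabla_{\bar q}\Gamma_{pj}^k$. By
\eqref{sym} the torsion is bounded by $K$. Consider
$P_{j\bar l}=g^{p\bar q}R_{p\bar qj\bar l}$. We have
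\begin{gather*}
 R_{p\bar qj\bar l}=-\p_p\p_{\bar q}g_{j\bar l}
   +g^{a\bar b}\p_pg_{j\bar b}\,\p_{\bar q}g_{a\bar l},\\
 g^{p\bar q}R_{j\bar lp\bar q}=-G_{j\bar l}
   =-F_{j\bar l}-\mu(g_{j\bar l}-\theta_{j\bar l}).
\end{gather*}
By \eqref{sym}, the terms of second order in $g$ and the terms quadratic in
$\Gamma,\bar\Gamma$ cancel in $R_{p\bar qj\bar l}-R_{j\bar lp\bar q}$. Hence $P$
is an affine function of $\Gamma$ and $\bar\Gamma$. Its coefficients are
polynomials in $\mu$, $g$, $g^{-1}$ and the derivatives of $\theta$ and $F$ of
order at most two. It follows that
\[
 |P|\le K(1+S^{1/2}),\qquad |\nabla P|\le K(1+S+Q^{1/2}).
\]
By the Bianchi identity, $g^{p\bar q}\nabla_p\nabla_{\bar q}\Gamma_{ij}^k$
equals $-\nabla_iP_j{}^k$ plus a contraction of the torsion with $R$. Commuting
the two derivatives adds a contraction of $P$ with $\Gamma$. Thus
\[
 LS\ge Q-KS^{1/2}(1+S+Q^{1/2}).
\]
Together with \eqref{Ltau} this shows that, for a suitable $K$,
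\[
 LS\ge\tfrac12Q-K(1+S)^{3/2},\quad L\tau\ge S/K-K,\quad |\p\tau|^2\le KS,
 \quad|\p S|^2\le2SQ .
\]
Let $W=(8K^2+\tau)(1+S)$. Since $2|\p\tau||\p S|\le4K^2Q+S^2/(2K)$, we get
\[
 LW\ge(1+S)\Big(\frac SK-K\Big)-\frac{S^2}{2K}-(8K^2+n\Lambda)K(1+S)^{3/2}
 \ge\frac{W^2}{K'}-K'.
\]
Let $0\le\zeta\le1$ be a cut-off function in $B$, equal to $1$ on the smaller
ball. At a maximum point of $\zeta^2W$,
\[
 0\ge\zeta^2LW+W(L\zeta^2-8|\p\zeta|^2)\ge\zeta^2W^2/K'-K'-C\Lambda W.
\]
So $\zeta^2W\le K''$, and the lemma follows.
\end{proof}

\section{Regularity near the infimum}\label{inf}

We now prove Theorem~\ref{tool}, with
\[
 N=2n+1,\qquad \eta=\frac{\gamma}{10\,knN},
\]
where $k$ comes from Lemma~\ref{third}.

\medskip
\emph{Reduction to a torus.} The convolutions of $\psi$ converge uniformly and
are strictly $\theta$-psh near $\bar B$, so we may assume that $\psi$ is smooth.
Replacing $\theta,u,F$ by $\theta_\psi$, $u-\psi$, $F+\lambda\psi$, we may
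assume that $\psi=0$. Thus, for a slightly larger ball $B'$,
\[
 \theta>0\ \text{ on }\bar B',\qquad u>0\ \text{ on }\bar B'\setminus B,\qquad
 \min u=-M .
\]
Embed a neighbourhood of $\bar B'$ in a flat torus $\T$. Extend $F$ from
$\bar B'$ to a smooth function on $\T$, and $\theta$ to a Hermitian metric.
Choose $b\in C^\infty(\T)$ with $b<u$ on $\bar B$, $b>u$ on $\p B'$, and $b>0$
off $B'$. Define $\underline u=\max(u,b)$ in $B'$ and $\underline u=b$
elsewhere. Then $\underline u\in C^\gamma(\T)$, $\underline u=u$ on $\bar B$,
and $\min\underline u=-M$.

The compact set $E=\{\underline u=b\}$ is disjoint from $\bar B$. Adding to
$\theta$ a semipositive form that vanishes on $\bar B$ and is large on $E$, we
obtain a Hermitian metric $\Theta\ge\theta$ on $\T$ such that
\begin{equation}\label{Theta}
 \Theta=\theta\ \text{ on }\bar B,\qquad
 \Theta_b>0\ \text{ and }\ \Theta_b^n\ge e^{F+\lambda b}\beta^n\ \text{ on }E .
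\end{equation}

\medskip
\emph{The approximating equation.} We use a penalized obstacle problem, in the
spirit of Berman \cite{Be}. Let $\delta>0$ be small. Unless we say otherwise,
constants $C$ do not depend on $\delta$. Put
$\underline u^+=\max(\underline u,0)$ and $m_0=\max\underline u$. Convolution
gives $h\in C^\infty(\T)$ with
\[
 \underline u^+\le h\le\underline u^++C\delta^\gamma,\qquad
 |D^2h|\le C\delta^{-2}.
\]
Fix a smooth convex function $q$ on $\mathbb R$ with $q=0$ on $(-\infty,0]$,
$0\le q'\le1$ and $q(t)\ge t-1$. Consider on $\T$ the equation
\begin{equation}\label{pen}
 \Theta_v^n=e^G\beta^n,\quad\Theta_v>0,\qquad
 G=F+\lambda v+\delta(v-m_0)+q\Big(\frac{v-h}{\delta}\Big).
\end{equation}
We use the notation of Section~\ref{apriori} for $\Theta_v$. If $\Theta_v>0$,
then $\Delta v\ge-C$. As $q$ is convex, it follows that
\begin{equation}\label{DG}
 \Delta G\ge-C\ \text{ on }\{v\le h\},\qquad
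 \Delta G\ge-C\delta^{-3}\ \text{ on }\T .
\end{equation}

Equation \eqref{pen} has a smooth solution $v=v_\delta$. To see this, fix
$\delta$ and apply the continuity method to
\[
 \log\det g=sG+(1-s)(\log\det\Theta+v),\qquad0\le s\le1,
\]
starting from $v=0$. The derivative of the right hand side with respect to $v$
is at least $\delta$. This gives openness and, by the maximum principle, a
uniform bound on $v$. Then \eqref{DG} and Lemma~\ref{second} bound $\Delta v$,
so the right hand side is bounded in $C^{1/2}$. The Evans-Krylov estimate of
\cite{TWWY} bounds $v$ in $C^{2,\alpha}$ in terms of these quantities, and
Schauder theory gives closedness.

\medskip
\emph{Uniform convergence.} We claim that
\begin{equation}\label{close}
 v\ge\underline u\ \text{ and }\ e^G\le C\delta^{-2n}\ \text{ on }\T,\qquad
 0\le v-u\le C\delta^\gamma\ \text{ on }B .
\end{equation}
Suppose that $v-\underline u$ has a negative minimum at $x$. Then
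$v(x)<\min(h(x),m_0)$, so $G<F+\lambda\underline u$ at $x$. If $x\in E$, then
$v-b$ also has a minimum at $x$. So $\Theta_v\ge\Theta_b$ there, contrary to
\eqref{Theta}. If $x\notin E$, then near $x$ we have $\underline u=u$ and
$\Theta_u^n\ge e^{F+\lambda u}\beta^n$, contrary to Lemma~\ref{touch}. Thus
$v\ge\underline u\ge-M$.

At a maximum point of $v-h$ we have $\Theta_v\le\Theta_h$, hence
$e^G\le C\delta^{-2n}$. Since $v\ge-M$, we get
$q((v-h)/\delta)\le2n\log(1/\delta)+C$ at that point. By monotonicity of $q$ the
same holds everywhere. Therefore
\[
 v\le h+C\delta\log(1/\delta)\le\underline u^++C\delta^\gamma .
\]
In particular $v$ is uniformly bounded, and $e^G\le C\delta^{-2n}$ on $\T$.

In $B$ we have $\theta_v^n\ge e^{F+\lambda u-C\delta}\beta^n$, because
$v\ge u$ and $q\geq0$. By Minkowski's determinant inequality, the function
$v'=v+C'\delta|z|^2$ satisfies $\theta_{v'}^n\ge\theta_u^n$ in $B$ if $C'$ is
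large. On $\p B$ we have $\underline u^+=u$, so $v'\le u+C\delta^\gamma$ there.
Theorem~\ref{KN}(b) completes the proof of \eqref{close}.

\medskip
\emph{The Laplacian near the infimum.} Take
\[
 A=\frac NM\log\frac1\delta ,
\]
which exceeds $A_0$ for small $\delta$. Let $x$ be a maximum point of
$H=\log(1+\tau)-Av$. We apply Lemma~\ref{second}, with \eqref{DG} and
\eqref{close}. If $v(x)\le h(x)$, then $e^G\le C$ and $\tau\le C$ at $x$, so
$H(x)\le C+AM$. If $v(x)>h(x)$, then $v(x)>0$ and $1+\tau(x)\le C\delta^{-N}$.
By the choice of $A$ we again get $H(x)\le C+AM$. Hence
\[
 \log(1+\tau)\le C+N\,\frac{v+M}{M}\,\log\frac1\delta\qquad\text{on }\T .
\]
On $V=\{z\in B:u<-M+\eta M\}$ we have $v+M\le\eta M+C\delta^\gamma$, and
therefore
\[
 \tau\le C\delta^{-N\eta}\qquad\text{on }V.
\]
For small $\delta$ we also have $v<0\le h$ on $V$. So on $V$ the function
$G=F-\delta m_0+(\lambda+\delta)v$ is uniformly bounded, and
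\[
 \Lambda^{-1}\beta\le\theta_v\le\Lambda\beta,\qquad\Lambda=C\delta^{-nN\eta}.
\]

\medskip
\emph{Passage to the limit.} Let $B_0\Subset V$ be a ball. Lemma~\ref{third} and
the Schauder estimate for $\Delta$ give
\[
 \|v_\delta\|_{C^{2,1/2}(B_0)}\le C\Lambda^k\le C\delta^{-\gamma/10}.
\]
The difference $d_\delta=v_\delta-v_{\delta/2}$ satisfies the same bound, and
$|d_\delta|\le C\delta^\gamma$ by \eqref{close}. By interpolation,
\[
 \|d_\delta\|_{C^{2,1/4}(B_0)}\le
 C\|d_\delta\|_{C^0(B_0)}^{1/10}\,\|d_\delta\|_{C^{2,1/2}(B_0)}^{9/10}
 \le C\delta^{\gamma/100}.
\]
Summing over $\delta=2^{-j}$ we find that $u\in C^{2,1/4}(B_0)$. Now $\theta_u$
is continuous and positive definite on $B_0$, and Schauder theory shows that $u$
is smooth there. Theorem~\ref{tool} is proved. \qed

\medskip
Approximation together with a polynomial third order estimate was used by Li, Li
and Zhang \cite{LLZ} for solutions assumed to be in $C^{1,\alpha}$ with $\alpha$
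close to $1$. Here any H\"older exponent suffices, because $\eta$ is at our
disposal.

\section{Regularity on compact sublevel sets}\label{sub}

\begin{prop}\label{spread}
Let $U\subset X$ be open and $F\in C^\infty(U)$. Let $u$ be a locally H\"older
continuous $\theta$-psh solution of $\theta_u^n=e^{F+\lambda u}\omega^n$ in $U$,
where $\lambda\ge0$ or $d\theta=0$. If $\psi$ is smooth and strictly
$\theta$-psh in $U$ and the set $\{u\le\psi\}$ is compact, then $u$ is smooth in
a neighbourhood of this set.
\end{prop}

\begin{proof}
Let $U\setminus\Sigma$ be the largest open set on which $u$ is smooth. On it
$\theta_u$ is positive definite. If $\Sigma$ meets $\{u\le\psi\}$, then $u-\psi$
attains its minimum over $\Sigma$ at some point $x$. After adding a constant to
$\psi$ we have
\begin{equation}\label{contact}
 x\in\Sigma,\qquad\psi(x)=u(x),\qquad\psi\le u\ \text{ on }\Sigma .
\end{equation}
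We show, by a local argument, that this is impossible. Take a coordinate ball
$B=\{|z|<1\}\Subset U$ centred at $x$.

\medskip
\emph{The case $\lambda\ge0$.} Let $\gamma$ be a H\"older exponent of $u$ near
$\bar B$ and let $\eta=\eta(n,\gamma)$. For small $\kappa>0$ the function
$\psi_1=\psi+\kappa(1-2|z|^2)$ is strictly $\theta$-psh near $\bar B$. By
\eqref{contact} the compact set
\[
 Y=\{z\in\bar B:\psi_1-u\ge(1+\eta)\kappa\}\cup\{z\in\p B:\psi_1-u\ge0\}
\]
is disjoint from $\Sigma$. Choose a smooth function $\zeta\ge0$, compactly
supported in $U\setminus\Sigma$, with $\zeta>\psi_1-u$ on $Y$. Put
\[
 \psi_2=(1-\ve)u+\ve(\psi_1-\zeta).
\]
Since $\theta_u$ is smooth and positive on the support of $\zeta$, we have
$(1-\ve)\theta_u-\ve\,dd^c\zeta\ge0$ for small $\ve>0$. Then $\psi_2$ is
continuous and strictly $\theta$-psh near $\bar B$. Moreover $\psi_2<u$ on
$\p B$, and
\[
 (\psi_2-u)(x)=\ve\kappa,\qquad M:=\sup_B(\psi_2-u)\le(1+\eta)\ve\kappa .
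\]
Thus $(\psi_2-u)(x)>(1-\eta)M$. By Theorem~\ref{tool}, $u$ is smooth near $x$, a
contradiction.

\medskip
\emph{The case $\lambda<0$, $d\theta=0$.} Adding a local potential to $u$ and
$\psi$ and changing $F$, we may assume that $\theta=0$ and
$(dd^cu)^n=e^{F+\lambda u}\beta^n$ in $B$. We use the classical cone
construction. Let $\mu=-\lambda/(n+1)$, and for $(z,\xi)\in B\times\C$ put
\[
 \tilde u=e^{\mu u(z)+\xi+\bar\xi},\qquad
 \tilde\psi=e^{\mu\psi(z)+\xi+\bar\xi}.
\]
Then $\tilde u$ is psh and locally H\"older continuous, and $\tilde\psi$ is
smooth and strictly psh. We have
\begin{align*}
 (dd^c\tilde u)^{n+1}
 &=(n+1)\mu^n\,\tilde u^{\,n+1}(dd^cu)^n\wedge i\,d\xi\wedge d\bar\xi\\
 &=(n+1)\mu^ne^{F+(n+1)(\xi+\bar\xi)}\beta^n\wedge i\,d\xi\wedge d\bar\xi .
\end{align*}
The first identity holds for smooth psh functions $u$ and passes to uniform
limits. The singular set of $\tilde u$ is $(\Sigma\cap B)\times\C$, and
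\eqref{contact} holds for $\tilde u,\tilde\psi$ at $(x,0)$. This contradicts the
first case in dimension $n+1$.
\end{proof}

\section{Smooth solutions on a compact Hermitian manifold}\label{global}

After rescaling $\omega$ and subtracting a constant from $\rho$, we assume that
$\theta_\rho\ge3\omega$ and $\rho\le0$. Fix $c_0\in(0,1)$ so small that
$\theta_{(1-c_0)\rho}\ge\omega$. If $\vp$ has minimal singularities, then $\vp$
is locally bounded in $\Omega$ and
\begin{equation}\label{proper}
 \vp-\rho\ge c_0|\rho|-C\quad\text{in }\Omega .
\end{equation}

\subsection{H\"older continuity}

\begin{prop}\label{holder}
If $\vp$ is $\theta$-psh with minimal singularities and
$\theta_\vp^n=f\omega^n$ in $\Omega$ with $f\in L^p$, $p>1$, then $\vp$ is
locally H\"older continuous in $\Omega$.
\end{prop}

This is known in the K\"ahler case \cite{DDGHKZ}; for Hermitian versions see
\cite{KN19,LPT,Da}. We follow the scheme of these papers. As any exponent will
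do, Demailly's regularization can be replaced by an elementary gluing, as in
\cite{BK}.

Choose finitely many charts $z^{(i)}$, each defined near $\{|z^{(i)}|\le4\}$,
such that the balls $B_i=\{|z^{(i)}|<1\}$ cover $X$. In the $i$-th chart set
$\vp_i(z,t)=\sup_{|\zeta|\le t}\vp(z+\zeta)$.

\begin{lemma}\label{reg}
There is $C$ such that for all small $0<\delta\le c$ there is a quasi-psh
function $\Phi$ on $X$ with
\begin{gather*}
 \vp\le\Phi\le C,\qquad\theta_\Phi\ge-Cc\,\omega,\qquad
 \int_X(\Phi-\vp)\,\omega^n\le C\delta^{1/2},\\
 \Phi(z)\ge\inf_{0<t<\delta}\big[\vp_i(z,t)+c\log(\delta/t)\big]
 \quad\text{on }B_i .
\end{gather*}
\end{lemma}

\begin{proof}
Work in the $i$-th chart, with $|z|<3$, $|\zeta|\le1$ and $\xi\in\C$,
$0<|\xi|<\delta$. The pull-back of $\theta$ by $(z,\xi)\mapsto z+\xi\zeta$ is at
most
\[
 \theta(z)+C\big(\delta\,\omega(z)+|\xi|^{-1}i\,d\xi\wedge d\bar\xi\big).
\]
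So for a uniform $K$ the function $\vp(z+\xi\zeta)+K|\xi|$ is
$(\theta+K\delta\omega)(z)$-psh in $(z,\xi)$. So is its supremum over $\zeta$,
which is $\vp_i(z,|\xi|)+K|\xi|$. Kiselman's minimum principle \cite{Ki} states
that the infimum over $\xi$ of a psh function on such a product domain, depending
on $\xi$ only through $|\xi|$, is psh. It shows that
\[
 \Phi_i(z)=\inf_{0<t<\delta}\big[\vp_i(z,t)+Kt+c\log(\delta/t)\big]
\]
is $(\theta+K\delta\omega)$-psh. Indeed, a function is psh with respect to a
smooth form exactly when it becomes psh after adding any smooth local function
whose $dd^c$ dominates that form. Clearly
$\vp\le\Phi_i\le\vp_i(\cdot,\delta)+K\delta$.

There is $R>1$ such that, at points where $|z^{(i)}|,|z^{(j)}|\le2$, the ball of
radius $t/R$ in the $i$-th chart lies in the ball of radius $t$ in the $j$-th
chart for small $t$. At such points $\Phi_i\le\Phi_j+c\log R$. Take smooth
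functions $\chi_i\le0$ with $\chi_i=0$ on $B_i$ and $\chi_i=-\log R$ where
$|z^{(i)}|\ge3/2$. Define
\[
 \Phi(x)=\max\{\Phi_i(x)+c\chi_i(x):|z^{(i)}(x)|<2\}.
\]
Where $|z^{(i)}|\ge3/2$, the $i$-th term does not exceed the $j$-th one for any
$j$ with $x\in B_j$. Hence $\Phi$ is $(\theta+Cc\,\omega)$-psh, and
$\Phi\ge\Phi_i$ on $B_i$.

It remains to estimate the integral. In a chart, $\vp$ differs by a smooth
function from a negative psh function $u$. Let $u_r(z)$ be the mean of $u$ over
the ball of radius $r$ about $z$. The sub-mean value inequality gives
\[
 \sup_{|\zeta|\le\delta}u(z+\zeta)\le(1+\delta/r)^{-2n}u_r(z)
 \le u_r(z)+2n(\delta/r)|u_r(z)|.
\]
By Jensen's formula $\int_{|z|<2}(u_r-u)\beta^n\le Cr^2$. Now take
$r=\delta^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{holder}]
Fix $1<r<p$ and define $\ell$ by $\ell(1/r-1/p)=n+1$. For small $\ve>0$ take
$\Phi$ from Lemma~\ref{reg}, with $c=\ve/C$ and $\delta=\ve^{2\ell+4}$, so that
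$\theta_\Phi\ge-\ve\omega$. The set $E=\{\Phi>\vp+\ve\}$ has volume at most
$C\delta^{1/2}/\ve\le\ve^\ell$. By H\"older's inequality
$\|\mathbf 1_Ef\|_{L^r}\le\|f\|_{L^p}\,\ve^{n+1}$. So for small $\ve$,
Lemma~\ref{aux} gives an $\omega$-psh function $w$ with $-C_r\le w\le0$ and
$\ve^n\omega_w^n\ge2\cdot\mathbf 1_Ef\omega^n$. Put
\[
 \Psi=(1-\ve)\Phi+\ve(\rho+w).
\]
Then $\theta_\Psi\ge\ve\omega+\ve\omega_w$, and hence
$\theta_\Psi^n\ge2\theta_\vp^n$ on $E\cap\Omega$.

The function $(1-\ve)\Phi+\ve(1-c_0)\rho$ is $\theta$-psh on $X$. As $\vp$ has
minimal singularities, $\vp-\Psi\ge\ve c_0|\rho|-C_\ve$. Thus $\vp-\Psi$ is
bounded below and its sublevel sets are relatively compact in $\Omega$. On
$\Omega\setminus E$, by \eqref{proper},
\[
 \Psi\le\vp+\ve+\ve(\rho-\vp)\le\vp+C_1\ve ,
\]
with $C_1$ independent of $\ve$. If $m=\inf_\Omega(\vp-\Psi)$ were less than
$-C_1\ve$, then $\{\vp<\Psi+m+s_0\}$ would lie in $E$ for small $s_0$. This
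contradicts Lemma~\ref{minimum}. Therefore $\Psi\le\vp+C_1\ve$ in $\Omega$,
which gives
\[
 \Phi\le\vp+C\ve(1+|\rho|)\quad\text{in }\Omega .
\]
Let $z\in B_i$ range over a compact subset of $\Omega$. By Lemma~\ref{reg} there
is $t\in(0,\delta)$ with
\[
 [\vp_i(z,t)-\vp(z)]+c\log(\delta/t)\le C_2\,c ,
\]
where $C_2$ depends on the compact set but not on $z$ or $\ve$. Both summands
are nonnegative. Hence $t\ge e^{-C_2}\delta$ and
\[
 \vp_i(z,e^{-C_2}\delta)-\vp(z)\le C_2\,c\le C\delta^{1/(2\ell+4)} .
\]
This holds for all small $\delta$, and the proposition follows.
\end{proof}

\subsection{Smoothness and uniqueness}

We may assume that the function $\chi$ defining $Z$ is $\omega$-psh. By
\cite{BK} there are smooth $\omega$-psh functions $\chi_j$ decreasing to $\chi$.
By Dini's theorem $\chi_j\to-\infty$ uniformly on the compact set $Z$.

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{holder}, applied to the density $e^{\lambda\vp}f$, the
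solution is locally H\"older continuous in $\Omega$. Fix
$x\in U=\Omega\setminus Z$ and put
\[
 \psi=\rho+\chi_j+\vp(x)-\rho(x)-\chi(x).
\]
This function is smooth in $\Omega$, $\theta_\psi\ge2\omega$, and
$\psi(x)\ge\vp(x)$. By \eqref{proper},
\[
 \psi-\vp\le\chi_j-c_0|\rho|+C
\]
with $C$ independent of $j$. So the set $\{y\in\Omega:\vp(y)\le\psi(y)\}$ is
compact, and for large $j$ it does not meet $Z$. Proposition~\ref{spread} shows
that $\vp$ is smooth near $x$. The form $\theta_\vp$ is semipositive with
positive determinant there, hence positive.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{kahler}]
The current $T$ has minimal singularities by \cite[Theorem B]{BEGZ}. On $\Omega$
the non-pluripolar product is the Bedford-Taylor product, so Theorem~\ref{main}
applies with $Z=\emptyset$. In the second statement $e^{\lambda\vp}$ is
integrable, because the non-pluripolar product has finite mass. It therefore
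lies in some $L^p$, $p>1$: this is clear for $\lambda\ge0$ and is the openness
theorem \cite{Bern} for $\lambda<0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{unique}]
Let $\vp_1,\vp_2$ be two solutions. Their difference $d=\vp_1-\vp_2$ is bounded
and continuous on $\Omega$, and smooth on $U=\Omega\setminus Z$. The set
$X\setminus U$ is closed and pluripolar, so $U$ is connected. Choose an open
neighbourhood $W\ne X$ of $X\setminus U$ with $\|\mathbf 1_Wf\|_{L^p}$ so small
that Lemma~\ref{aux} provides a continuous $\omega$-psh function $w$ with
$\omega_w^n\ge2f\omega^n$ in $W$. Put $\psi_j=\rho+\chi_j+w$, so that
$\theta_{\psi_j}\ge\omega+\omega_w$.

Fix $t>0$. By \eqref{proper} the function $d+t(\psi_j-\vp_2)$ attains its
maximum over $\Omega$ at some point $y$. At a fixed point of $U$ it is bounded
below uniformly in $j$, while on $Z\cap\Omega$ it tends uniformly to $-\infty$.
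So $y\in U$ for large $j$.

Suppose that $y\in W$. For the smooth function $v=\vp_2-d/t$, the difference
$v-\psi_j$ has a local minimum at $y$. Hence $\theta_v\ge\omega$ at $y$, and
$\theta_v^n\ge2f\omega^n$ at $y$ by Lemma~\ref{touch}. Since
$(1+t)\theta_{\vp_2}=\theta_{\vp_1}+t\theta_v$, Minkowski's inequality gives
\[
 (1+t)f(y)^{1/n}\ge f(y)^{1/n}+t(2f(y))^{1/n},
\]
which is false. Thus $y\in X\setminus W$, and for large $j$
\[
 d+t(\psi_j-\vp_2)\le\max_{X\setminus W}d+Ct\quad\text{in }U,
\]
with $C$ independent of $j$ and $t$. Letting $j\to\infty$ and then $t\to0$, we
see that $d$ attains its maximum over $U$. In $U$ it satisfies the linear
elliptic equation
\[
 dd^cd\wedge\sum_{k=0}^{n-1}\theta_{\vp_1}^k\wedge\theta_{\vp_2}^{n-1-k}=0 .
\]
By the strong maximum principle $d$ is constant on $U$. Hence
$\vp_1=\vp_2+\mathrm{const}$ almost everywhere, and so everywhere on $X$.
\end{proof}

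\end{document}
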